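\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=450pt,totalheight=650pt]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\sI}{\mathcal I}\newcommand{\sF}{\mathcal F}
\newcommand{\sD}{\mathcal D}\newcommand{\sV}{\mathcal V}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}\newcommand{\scc}{\mathsf c}
\newcommand{\bL}{\mathbf L}\newcommand{\bLa}{\boldsymbol\Lambda}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Smoothing of degenerate and fractional Radon transforms\\ on fractal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
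We study operators $Tf(x)=\psi(x)\int f(\gamma_t(x))K(t)\,dt$ which average over
$N$-dimensional submanifolds of $\R^n$ against a smooth or fractional kernel. We assume only
that the two projections of the canonical relation are finite maps. This allows singularities
of any order and corank, and it holds generically in every dimension and codimension. For large
$p$, we prove that $T$ maps an $L^p$ Sobolev space of negative order into $L^p(\nu)$ whenever
$\nu$ is a Frostman measure of dimension greater than $n-N$. The threshold is optimal, and
agrees with the one for nondegenerate transforms. Consequently, any subfamily of dimension
greater than $n-N$ has union of positive Lebesgue measure, and the maximal function over $N-1$
of the parameters is bounded on $L^p$.
\end{abstract}

\tableofcontents

\section{Introduction}
Christ, Nagel, Stein, and Wainger \cite{CNSW} found the curvature condition on $\gamma$ under
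which the operator
\begin{equation}\label{EqT}
Tf(x)=\psi(x)\int f(\gamma_t(x))K(t)\,dt
\end{equation}
gains some derivatives on $L^p$. Here $\gamma_t(x)$ is smooth near $(0,0)\in\R^N\times\R^n$,
$\gamma_0(x)\equiv x$, $\psi$ is a cutoff, and $K$ is a fractional kernel. Street \cite{St}
determined the exact gain when the order of $K$ is close to $0$. In that range the kernel limits
the smoothing. For kernels of larger order, and for smooth ones, the submanifolds
$$\Sigma_x=\{\gamma_t(x):|t|<a\}$$
limit it, and much less is known. This paper concerns that second regime.

Suppose the $\Sigma_x$ have dimension $N$ and codimension $m=n-N\ge1$. Take $K$ smooth and
$p\ge2$. Then $T$ gains at most $N/p$ derivatives on $L^p$, and it gains this many when its
canonical relation is a local graph. If $\nu(B(x,r))\le r^\alpha$ for all balls, restriction to
$\nu$ costs $(n-\alpha)/p+\epsilon$ derivatives. A nondegenerate $T$ therefore satisfies
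\begin{equation}\label{EqModel}
T:L^p_s\to L^p(\nu),\qquad s>(m-\alpha)/p .
\end{equation}
The point of \eqref{EqModel} is that $s$ may be negative once $\alpha>m$. This is the property
from which absolute continuity and maximal theorems follow. However, nondegenerate transforms do
not exist when $m>N$, and the unavoidable singularities grow worse with the codimension.

We prove that these singularities do not move the threshold. Assume that both projections of the
canonical relation are finite maps. Then, for large $p$, $T:L^p_s\to L^p(\nu)$ for some $s<0$
whenever $\alpha>m$, and \eqref{EqModel} holds for $\alpha\le m$ with an arbitrarily small
addition to $m-\alpha$. We do not obtain the best negative $s$. In particular, we do not prove
that $T$ gains $N/p$ derivatives with respect to Lebesgue measure.

Section \ref{SecConv} describes the case of convolutions, and Section \ref{SecPast} discusses
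earlier work. Sections \ref{SecDef} and \ref{SecRes} contain the definitions and results. In
Section \ref{SecFin} we extract two consequences of finiteness. Sections
\ref{SecSuper}--\ref{SecCover} prove a covering estimate with a $\delta^{-\epsilon}$ loss, for
which only the left projection matters. In Section \ref{SecRadon} we use the right projection to
turn that loss into a power gain. Section \ref{SecOpt} treats optimality.

\subsection{The translation invariant case}\label{SecConv}
Let $\gamma_t(x)=x+\Gamma(t)$, where $\Gamma$ parameterizes a small piece $S$ of an
$N$-dimensional submanifold. Our hypothesis says that for each $\xi\ne0$, either $0$ is a regular
point of $\xi\cdot\Gamma$, or it is a critical point of finite Milnor number. For every $N$ and
$m$, an example is
\begin{equation}\label{EqEx}
\Gamma(t)=(t,Q_2(t),\dots,Q_{m+1}(t)),
\end{equation}
where $Q_j$ is homogeneous of degree $j$ and has no nonzero complex critical point.

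\begin{thm}
Under this hypothesis, $E+S$ has positive Lebesgue measure for every Borel set $E\subset\R^n$
with $\dim_H E>n-N$.
\end{thm}
\begin{proof}This follows from Corollary \ref{CorAC} by localizing and translating $E$.\end{proof}

No useful Fourier decay is available here. If $N$ is fixed and $n\to\infty$, some function
$\xi\cdot\Gamma$ vanishes to an order tending to infinity. The gain of $T$ on $L^2$ then tends to
$0$, for every choice of $\Gamma$.

\subsection{Past work}\label{SecPast}
The nondegenerate theory is that of rotational curvature, due to Phong and Stein \cite{PhS}.
Sharp estimates for kernels of small order are due to Greenblatt \cite{Gr} and Street \cite{St}.
For convolution with a curve, the gain $1/p$ for large $p$ was proved by Pramanik and Seeger
\cite{PrS} in $\R^3$, by Beltran, Guo, Hickman, and Seeger \cite{BGHS} in $\R^4$, and by Ko, Lee,
and Oh \cite{KLO} in general. Ham, Ko, Lee, and Oh \cite{HKLO} applied such estimates to fractal
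measures and unions of curves.

The threshold for positive measure was found for spheres by Mitsis \cite{Mi} and for circles by
Wolff \cite{Wo}. Iosevich, Li, and Taylor \cite{ILT} obtained it by $L^2$ methods for
nondegenerate families, and for hypersurfaces whose rotational curvature vanishes to finite order.
We know of no earlier result which reaches the threshold for generic families with $N\ge2$ and
arbitrary codimension.

Our covering estimate is a restricted projection theorem. For such theorems in dimension or
codimension one see Gan, Guo, and Wang \cite{GGW}. Cohen, Shmerkin, Wang, and Zakharov
\cite{CSWZ} treat all ranks when the family avoids Schubert cycles at every scale. Our families
need not do so.

Three ideas are borrowed. First, a quaternionic Monge--Amp\`ere energy in three real variables
per coordinate is superharmonic in an auxiliary parameter. This idea comes from OpenAI's proof of
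the local smoothing conjecture \cite{OA}; see the exposition \cite{XW}. Section \ref{SecSuper}
proves the variant we need, and Lemmas \ref{LemMake} and \ref{LemProj} express its Kakeya
consequence. Second, we replace polynomial curves by lines in a larger space, as Nadjimzadah
\cite{Na} does. Third, the construction in Lemma \ref{LemCount} is modeled on Catlin's bounded
plurisubharmonic functions with large Hessian \cite{Ca}. No result of these papers is assumed.

\section{Definitions: Kernels, measures, and surfaces}\label{SecDef}
We write $B^n(r)$ or $B_r$ for a ball centered at $0$, and $L^p_s$ for the usual Sobolev space.

\begin{defn}
A \textbf{kernel} is a function $K\in L^1(\R^N)$, supported in $B^N(a)$, such that
$\|K(\cdot+h)-K\|_1\lesssim|h|^\varsigma$ for some $\varsigma>0$.
\end{defn}
This includes smooth kernels and fractional kernels of every negative order. By Sobolev
embedding $K\in L^q$ for some $q>1$, so $\int_Y|K|\lesssim|Y|^{1-1/q}$. We take
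$\psi\in C_0^\infty(B^n(a))$ throughout.

\begin{defn}
For a Borel measure $\nu\ge 0$ on $B^n(a)$, set
$$[\nu]_\alpha=\sup_{x,\,r>0}r^{-\alpha}\nu(B(x,r)),\qquad
[\nu]_{\alpha,\delta}=\sup_{x,\,r\ge\delta}r^{-\alpha}\nu(B(x,r)).$$
\end{defn}

\begin{defn}
Let $W(t,y)$ be a smooth real matrix with $N$ columns. It is \textbf{finite} if, for every row
vector $\xi\neq0$, the entries of $\xi W(t,0)$ generate an ideal of finite codimension in the ring
of smooth germs at $0\in\R^N$. We say $\gamma$ has \textbf{finite projections} if
$\partial_t\gamma(0,0)$ is injective and both
$$W^{\rm L}(t,x)=(\partial_x\gamma)^{-1}\partial_t\gamma\,(t,x),\qquad
W^{\rm R}(t,y)=(\partial_t\gamma)(t,\gamma_t^{-1}(y))$$
are finite.
\end{defn}
The equations $\xi W^{\rm L}=0$ and $\xi W^{\rm R}=0$ define the fibers of the two projections of
the canonical relation. Thus the definition says that both projections are finite map germs.

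\begin{rmk}
The condition is generic. Let $\mathfrak m$ be the maximal ideal. If $I+\mathfrak m^j$ has
codimension less than $j$, then $I$ has finite codimension by Nakayama's lemma. Requiring this of
both ideals, for all complex $\xi\ne0$, is a Zariski open condition on a finite jet of $\gamma$.
For large $j$ it is satisfied by \eqref{EqEx}.
\end{rmk}

\begin{defn}
Let $\pi_t(x)\in\R^m$ be smooth near $(0,0)\in\R^N\times\R^n$, where $n\ge m$ and $N$ are now
arbitrary. We call $\pi$ \textbf{unobstructed} if, for every $n\times m$ matrix $P$ with
orthonormal columns, $\det(\partial_x\pi_t(0)P)$ does not vanish to infinite order at $t=0$.
\end{defn}

\section{Results: Radon transforms}\label{SecRes}
\begin{thm}\label{ThmMain}
Suppose $\gamma$ has finite projections, and let $m=n-N\ge 1$. There is $a>0$ such that the
following hold for every operator \eqref{EqT}, uniformly over $\nu$ with $[\nu]_\alpha\le1$.
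\begin{itemize}
\item[(i)] If $\alpha>m$, there are $c>0$ and $p_0<\infty$ such that
$$\|Tf\|_{L^p(\nu)}\lesssim\|f\|_{L^p_{-c/p}},\qquad p_0\le p<\infty .$$
\item[(ii)] If $0<\alpha\le m$ and $\epsilon>0$, there is $p_0<\infty$ such that
$$\|Tf\|_{L^p(\nu)}\lesssim\|f\|_{L^p_{(m-\alpha+\epsilon)/p}},\qquad p_0\le p<\infty .$$
\end{itemize}
\end{thm}
\begin{proof}See Section \ref{SecRadon}.\end{proof}

The next two corollaries have the same hypothesis on $\gamma$.

\begin{cor}\label{CorAC}
If $[\nu]_\alpha<\infty$ for some $\alpha>m$, then $T^*\nu\in L^q_s$ for some $q>1$ and $s>0$. If
$E\subset B^n(a)$ is Borel and $\dim_HE>m$, then $\bigcup_{x\in E}\Sigma_x$ has positive Lebesgue
measure.
\end{cor}
\begin{proof}
The first claim follows from (i) by duality. For the second, take $\nu$ on a compact subset of $E$
by Frostman's lemma. Choose $K,\psi\ge0$ with $T^*\nu\ne0$. This measure is absolutely continuous
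and is carried by the union.
\end{proof}

\begin{cor}
Write $x=(x',x'')\in\R^{m+1}\times\R^{N-1}$ in any linear coordinates. For some $c>0$ and all
large $p<\infty$,
$$\Big\|\sup_{x''}|Tf(x',x'')|\Big\|_{L^p(dx')}\lesssim\|f\|_{L^p_{-c/p}}\lesssim\|f\|_{L^p}.$$
\end{cor}
\begin{proof}
Lift Lebesgue measure to the graph of a measurable function $x''(x')$, and apply (i) with
$\alpha=m+1$.
\end{proof}

The geometric input is the following covering estimate.

\begin{thm}\label{ThmCover}
Let $\pi$ be unobstructed. There is $a>0$ such that for every $\epsilon>0$ there is $\eta>0$ with
the following property. If $0<\delta\le1$ is dyadic and $F\subset\R^N\times\R^m$ is a union of
dyadic $\delta$-cubes, then for every $\nu$,
$$\nu\big\{x:\ |\{t\in B^N(a):(t,\pi_t(x))\in F\}|\ge\delta^\eta\big\}
\lesssim_\epsilon\delta^{-\epsilon}[\nu]_{m,\delta}|F| .$$
\end{thm}
\begin{proof}See Section \ref{SecCover}.\end{proof}

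\begin{rmk}
It follows that $\dim_H\pi_t(E)=\min(m,\dim_HE)$ for almost every $t\in B^N(a)$, for each Borel
set $E\subset B^n(a)$. Indeed, let $[\nu]_\alpha\le1$ with $\alpha\le m$, and let $F$ consist of
the cubes meeting $\{(t,y):\pi_{t*}\nu(B(y,\delta))\ge\delta^{\alpha-2\epsilon}\}$. Then
$|F|\lesssim\delta^{m-\alpha+2\epsilon}$, and the Borel--Cantelli lemma applies.
\end{rmk}

\section{Proofs: Finite projections}\label{SecFin}
\begin{lemma}\label{LemLoj}
Let $W$ be finite. There are $a,c>0$ and $j$ such that, for $|\xi|=1$, $|y|<a$, and $0<\theta<1$,
the set $\{|t|<a:|\xi W(t,y)|\le\theta\}$ is covered by $O(1)$ balls of radius $\theta^c$.
Moreover, the ideal generated by $\xi W(t,0)$ contains $\mathfrak m^j$.
\end{lemma}
\begin{proof}
By compactness we may take $\xi$ near a fixed $\xi_0$, and we may assume $\xi_0W(0,0)=0$. The germ
$(t,y,\xi)\mapsto(\xi W,y,\xi)$ has a finite dimensional local algebra. By Malgrange's preparation
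theorem \cite{Ma}, the germs on the source form a finitely generated module over the germs on the
target. Hence each $t_i$ satisfies an identity
$$t_i^k+\sum_{l<k}c_{il}(\xi W,y,\xi)\,t_i^l=0$$
with $c_{il}$ smooth. Replace the first argument of $c_{il}$ by $0$. This gives a monic polynomial
in $t_i$, with coefficients depending on $(y,\xi)$, which is $O(\theta)$ on the set in question.
So $t_i$ is within $O(\theta^{1/k})$ of one of its roots. For $y=0$ this polynomial lies in the
ideal, and it divides $t_i^k$ in the ring of germs.
\end{proof}

After a rotation, we may use the first $N$ coordinates of $\gamma_t(x)$ as a new parameter $s$.
Then $\Sigma_x$ lies in a graph $\{(s,\pi_s(x))\}$, and $ds\approx dt$.

\begin{lemma}\label{LemUnob}
If $W^{\rm L}$ is finite, then $\pi$ is unobstructed.
\end{lemma}
\begin{proof}
Let the rows of an $N\times n$ matrix $Q$ span the annihilator of the range of $P$. The square
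matrix $B(t)=QW^{\rm L}(t,0)$ is finite, and $\det B(t)$ is a nonvanishing multiple of
$\det(\partial_x\pi_s(0)P)$. Suppose it vanishes to infinite order.

Artin's theorem \cite{Ar} says that a formal solution of an analytic equation agrees, to any
prescribed order, with a convergent solution. So there is a real analytic $\tilde B$ with
$\det\tilde B\equiv0$ and $\tilde B\equiv B$ modulo $\mathfrak m^{j+1}$. Here $j$ comes from Lemma
\ref{LemLoj}. By Nakayama's lemma $\tilde B$ is finite. By Lemma \ref{LemLoj}, each
$\zeta\tilde B$ with $\zeta\in S^{N-1}$ has finitely many zeros in a fixed neighborhood of $0$.

On an open subset of that neighborhood where $\tilde B$ has constant rank, there is a smooth
$\zeta(t)\in S^{N-1}$ with $\zeta(t)\tilde B(t)=0$. By the rank theorem, $\zeta$ is constant on
some curve. This is a contradiction.
\end{proof}

\section{Proofs: A superharmonic function}\label{SecSuper}
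Fix $M\ge1$. Write points of $\R^{3M}$ as $(\sa,\sbb,\scc)$, and let $\mathbb T$ be a flat torus
covered by $\R^{3M}$. A \emph{form} is a smooth function on $\mathbb T$ with values in the complex
exterior algebra on generators $e_1,\bar e_1,\dots,e_M,\bar e_M$. Let $J$ be the antilinear
automorphism with $Je_j=\bar e_j$ and $J\bar e_j=-e_j$. Put $\omega=\sum e_j\wedge\bar e_j$, and
identify forms of top degree with functions by setting $\omega^M=1$.

A $2$-form is \emph{real} if $J$ fixes it, and \emph{nonnegative} if it is pointwise a sum of
terms $\xi\wedge J\xi$. We use the following linear algebra; see \cite{AV}. Real $2$-forms
$\Omega$ correspond to quaternionic Hermitian matrices, with $\omega$ the identity and $\Omega^M$
the product of the eigenvalues. A positive definite form and a real form can be diagonalized
together. A product of $M$ nonnegative forms is nonnegative. In particular, $\log\Omega^M$ is
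increasing and concave on positive definite forms.

Define
$$\partial=\sum e_j\partial_{\sa_j},\quad \bar\partial=\sum\bar e_j\partial_{\sa_j},\quad
D=\sum e_j(\partial_{\sbb_j}-i\partial_{\scc_j}),\quad
\bar D=\sum\bar e_j(\partial_{\sbb_j}+i\partial_{\scc_j}).$$
For $\tau=(t,s)\in\C^2$, define
$$d=D-t\partial-s\bar\partial,\qquad d'=\bar D-\bar t\bar\partial+\bar s\partial .$$
These operators are anticommuting antiderivations of square zero, and $J(d\phi)=d'\bar\phi$ for
functions $\phi$. For real $u$, the form $dd'u$ depends linearly on the Hessian of $u$. If $\ell$
is a real linear function, the Hessian $\ell\otimes\ell$ gives $d\ell\wedge J d\ell$. So this
dependence is monotone, and it is elliptic when $s\ne0$.

Call a smooth real $u$ \emph{$\tau$-admissible} if $\Omega_u:=\omega+dd'u\ge0$. Its energy is
\begin{equation}\label{EqEnergy}
\sI_\tau(u)=-\sum_{j=0}^M\binom Mj\frac1{j+1}\int u\,(dd'u)^j\omega^{M-j}
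=-\frac1{M+1}\sum_{j=0}^M\int u\,\Omega_u^j\,\omega^{M-j}.
\end{equation}
By integration by parts, the first and second variations in the direction $\phi$ are
$-\int\phi\,\Omega_u^M$ and $M\int d\phi\wedge d'\phi\wedge\Omega_u^{M-1}$. Thus, on admissible
functions, $\sI_\tau$ is decreasing, convex, and translation invariant. Also
$\sI_\tau(u)\ge-\int u$, and $\sI_\tau(u)\ge\frac1{M+1}\int|u|\Omega_u^M$ if $u\le0$.

\begin{prop}\label{PropSuper}
Let $g\ge0$ be smooth and $s\neq0$. The functional $\int(1-e^v)(1+g)-\sI_\tau(v)$ attains a
maximum $\sF_g(\tau)$ over $\tau$-admissible $v$. The maximizer $u=u_{g,\tau}$ solves
\begin{equation}\label{EqMA}
\Omega_u^M=e^u(1+g),
\end{equation}
and the following hold.
\begin{itemize}
\item[(a)] $u\le0$, $\sI_\tau(u)\le\int g$, and $0\le\sF_g(\tau)\le\int(1-e^u)g$.
\item[(b)] $\sF_g(\tau)\ge\int(1-e^v)g-\sI_\tau(v)$ for every $\tau$-admissible $v\le0$.
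\item[(c)] Let $\mu$ be a probability measure on $\{|\tau|\le A,\ s\ne0\}$ with
$\sup_{\tau'}\int|\tau-\tau'|^{-2}d\mu(\tau)\le U$. Then
$\int\sF_g\,d\mu\le C_AU\sF_g(\tau_1)$ for every $\tau_1$ in the same set.
\end{itemize}
\end{prop}
\begin{proof}
We solve $\log\Omega_u^M=u+\lambda\log(1+g)$, $0\le\lambda\le1$, by the continuity method. The
linearized operator is elliptic with zeroth order coefficient $-1$, so it is invertible. The
maximum principle gives $-\log(1+\|g\|_\infty)\le u\le0$. Differentiate the equation twice in a
fixed direction $h$. Concavity and the maximum principle bound $\partial_h^2u$ from above. Since
$dd'u\wedge\omega^{M-1}\ge-1$, and the operator on the left is elliptic, the full Hessian is
bounded. The equation is now uniformly elliptic and concave, so the Evans--Krylov theorem and
Schauder estimates \cite[Chapter 17]{GT} bound all derivatives. This gives a solution, which is
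smooth in $\tau$ by the implicit function theorem. It is a critical point of a concave functional,
hence a maximizer.

Testing $v=0$ gives $\sF_g\ge0$. Since $\int\Omega_u^M=|\mathbb T|$, we have
$\sF_g=\int g-\sI_\tau(u)$. Also $\sI_\tau(u)\ge-\int u\ge\int(1-e^u)$. These facts give (a), and
(b) is immediate.

For (c), we show that $\Delta\sF_g\le0$, where
$\Delta=\partial_t\partial_{\bar t}+\partial_s\partial_{\bar s}$. Put $\Omega=\Omega_u$, and
introduce the nonnegative Hermitian product
$\langle\xi,\zeta\rangle=\int\xi\wedge J\zeta\wedge\Omega^{M-1}$ on $1$-forms.

First hold $u$ fixed. Write $h=dd'u$, $\Theta=\partial u\wedge\bar\partial u$, and
$I_j=\int uh^j$, suppressing the factor $\omega^{M-j}$. Integration by parts gives
$$\partial_tI_j=j\int\partial u\wedge d'u\wedge h^{j-1},\qquad
\partial_sI_j=j\int\bar\partial u\wedge d'u\wedge h^{j-1}.$$
Since $\partial_{\bar t}d'=-\bar\partial$ and $\partial_{\bar s}d'=\partial$,
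$$\Delta I_j=-2j\int\Theta h^{j-1}+j(j-1)\int d\Theta\wedge d'u\wedge h^{j-2}
=-j(j+1)\int\Theta h^{j-1}.$$
By \eqref{EqEnergy}, $-\Delta\sI_\tau(u)=-M\|\partial u\|^2$ for fixed $u$.

Now let $u=u_{g,\tau}$ vary, and write $u_t,u_s$ for its complex derivatives. For fixed $u$ and
$\phi$, we have $\partial_t\int\bar\phi\,\Omega^M=M\langle\partial u,d\phi\rangle$ and
$\partial_s\int\bar\phi\,\Omega^M=M\langle\bar\partial u,d\phi\rangle$. Because $u$ is a critical
point, it follows that
\begin{equation}\label{EqLap}
M^{-1}\Delta\sF_g=-\|\partial u\|^2+\langle\partial u,du_t\rangle+\langle\bar\partial u,du_s\rangle .
\end{equation}
Differentiate \eqref{EqMA} in $t$ and integrate against $\overline{u_t}$. The result is
$$\langle\partial u,du_t\rangle=\|du_t\|^2+M^{-1}\int|u_t|^2\Omega^M\ge\|du_t\|^2 .$$
In the same way, $\langle\bar\partial u,du_s\rangle$ is real and at least $\|du_s\|^2$.

Set $\xi=du_t-Jdu_s$. The two summands are orthogonal, because
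$\int du_t\wedge du_s\wedge\Omega^{M-1}=0$. Also $J\partial u=\bar\partial u$ and
$\langle J\xi_1,J\xi_2\rangle=\langle\xi_2,\xi_1\rangle$. Hence the last two terms of
\eqref{EqLap} add up to $\langle\partial u,\xi\rangle$, and
$\langle\partial u,\xi\rangle\ge\|\xi\|^2$. By Cauchy--Schwarz,
$\langle\partial u,\xi\rangle\le\|\partial u\|^2$. Therefore $\Delta\sF_g\le0$.

The plane $\{s=0\}$ is polar in $\R^4$, and $\sF_g$ is bounded. So $\sF_g$ extends to a
nonnegative superharmonic function on $\R^4$. By the Riesz decomposition \cite{AG}, it is a
nonnegative constant plus a positive superposition of the functions $|\tau-\tau'|^{-2}$.
Inequality (c) holds for each of these, since $U\ge(2A)^{-2}$.
\end{proof}

\section{Proofs: Potentials}\label{SecPot}
In Sections \ref{SecPot}--\ref{SecCover}, $\delta$ runs through a sequence tending to $0$, all
sets and functions may depend on $\delta$, and assertions are made for small $\delta$. Constants
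in $\lesssim$ are independent of $\delta$. We write $X\lessapprox Y$ if
$X\le C_\epsilon\delta^{-\epsilon}Y$ for every $\epsilon>0$.

Fix $A\ge1$, and put $\tau_0=(0,1)$ and $\sI=\sI_{\tau_0}$. For $R_0\gg A$ there is a
$\tau_0$-admissible $\varphi_0\in C_0^\infty(B_{R_0/2})$ with $-1\le\varphi_0\le0$ and
$\varphi_0=-1$ on $B_{2A}$. We give $\mathbb T$ period $10R_0$. A \emph{potential} is a
$\tau_0$-admissible $u\in C_0^\infty(B_{R_0})$ with $-1\le u\le0$ and
$|\nabla^iu|\lesssim\delta^{-i}$ for $i=1,2$. We identify $\R^{2M}$ with $\{\scc=0\}$, and for real
$t$ we set $\Pi_t(\sa,\sbb,\scc)=\sa+t\sbb$. Thus a point of $\R^{2M}$ is a line, and $\Pi_t$ is
its position at time $t$.

\begin{lemma}\label{LemMake}
Let $\nu$ be a probability measure on $B^{2M}(A)$. Let $\phi$ be a smooth even probability density
on $B_A\cap\{|\scc|\le\delta\}$, with $\|\nabla^i\phi\|_1\lesssim\delta^{-i}$ for $i=1,2$. Put
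$g_0=\nu*\phi$. Suppose that $F_t\subset\R^M$ and
$\int_{-A}^A\int_{\Pi_t^{-1}F_t}g_0\,dt\gtrapprox1$. Then there is a potential $u=u_1*\phi$, with
$|u_1|\le1$, such that
$$\int|u|\,d\nu\gtrapprox1,\qquad \sI(u)\lessapprox\int_{-A}^A|F_t+B_\delta|\,dt .$$
\end{lemma}
\begin{proof}
Let $\tau=(t+it_2,s)$ with $t\in[-A,A]$, $|t_2|\le1$, and $|s|=\delta$. In the coordinates
$q=((\sa+t\sbb-t_2\scc)/\delta,\sbb,\scc)$ we have $M\,dd'v\wedge\omega^{M-1}=\Delta_qv$. Let
$Z=\operatorname{supp}g_0\cap\Pi_t^{-1}F_t$. Choose a smooth $0\le g_1\le1$ which equals $1$ on the
unit neighborhood of $Z$ in these coordinates, with $\int g_1\lesssim|F_t+B_\delta|$.

Put $v=u_{g_1,\tau}$. On that neighborhood the arithmetic-geometric mean inequality gives
$1+\Delta_qv/M\ge(2e^v)^{1/M}$, and hence $\Delta_qv\ge2v+\log2$. Comparison with
$c(|q-q_0|^2-1)$ on unit balls shows that $v\le-c$ on $Z$. By Proposition \ref{PropSuper}(a,b),
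for every $\lambda>0$,
$$\sF_{\lambda g_0}(\tau)\ge c'\lambda\int_Zg_0-C|F_t+B_\delta| .$$
For a suitable $\lambda\lessapprox\int|F_t+B_\delta|\,dt$, the average of the right side over these
$\tau$ is $\gtrapprox\lambda$. The uniform measure on these $\tau$ has $U\lesssim\log(1/\delta)$,
so (c) gives $\sF_{\lambda g_0}(\tau_0)\gtrapprox\lambda$. By (a), $u_0=u_{\lambda g_0,\tau_0}$
satisfies $\sI(u_0)\le\lambda$ and $\int(1-e^{u_0})g_0\gtrapprox1$.

Take $u_1=\max(u_0,\varphi_0)$. It is the uniform limit of the admissible functions
$\epsilon\log(e^{u_0/\epsilon}+e^{\varphi_0/\epsilon})\ge u_0$. So $u=u_1*\phi$ is a potential, and
monotonicity and convexity give $\sI(u)\le\sI(u_0)$. Finally,
$\int|u|\,d\nu=\int|u_1|g_0\ge\int(1-e^{u_0})g_0$.
\end{proof}

Below, $\zeta$ denotes a smooth cutoff with $1_{B_{1/4}}\le\zeta\le1_{B_{1/2}}$.

\begin{lemma}\label{LemProj}
Let $u$ be a potential, $\beta\gtrapprox1$, and $Z=\{p\in\R^{2M}:u(p)\le-\beta\}$. Then
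$|\Pi_tZ|\lessapprox\sI(u)$, uniformly for $t\in[-A,A]$.
\end{lemma}
\begin{proof}
Choose $p_1,\dots,p_k\in Z$ so that the $\Pi_tp_i$ form a maximal $\delta$-separated subset of
$\Pi_tZ$. Let $r=c\beta\delta$ with $c$ small. For a small $\lambda>0$ put
$$g=\lambda^Mr^{-2M}\sum_i\zeta((\cdot-p_i)/r),\qquad\text{so that}\qquad \int g\approx k\lambda^Mr^M.$$

We first bound $\sF_g$ from above near $(t,0)$. Let $\sbb^i$ be the $\sbb$-component of $p_i$, put
$w_i=\sbb-\sbb^i+\sqrt{-1}\,\scc\in\C^M$, and set
$$v=2\lambda\sum_i\zeta\Big(\frac{\sa+t\sbb-\Pi_tp_i}\delta\Big)\zeta(w_i)\log(|w_i|^2+r^2).$$
The summands have disjoint supports, and $-C\lambda\log(1/r)\le v\le0$. At $\tau=(t,0)$, both $d$
and $d'$ annihilate $\sa+t\sbb$. Moreover $D\bar D\log(|w|^2+r^2)$ is nonnegative, and it is at
least $r^{-2}\omega$ for $|w|\le r$. By continuity, for some small $s\neq0$ we have at $\tau=(t,s)$
$$\Omega_v\ge e^{-C\lambda}\big(1+\lambda r^{-2}1_{\operatorname{supp}g}\big)\omega,\qquad
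\Omega_v^M\ge e^{-CM\lambda}(1+g).$$
Evaluating \eqref{EqMA} at a minimum of $u_{g,\tau}-v$ gives $u_{g,\tau}\ge v-CM\lambda$. By (a),
\begin{equation}\label{EqUp}
\sF_g(t,s)\lesssim\lambda\log(1/r)\int g .
\end{equation}

Next, let $\tau=(it_2,s)$ with $|t_2|\le1$ and $|s|=1$. The function
$\tilde u=u(\sa-t_2\scc,\sbb,\scc)$ is $\tau$-admissible, and $\sI_\tau(\tilde u)=\sI(u)$. Indeed,
the shear removes $t_2$, and an automorphism $e_j\mapsto e^{i\vartheta}e_j$,
$\bar e_j\mapsto e^{-i\vartheta}\bar e_j$ removes the argument of $s$. If
$|\tau'-\tau|\le\delta^{2M+1}$, the bound on $\nabla^2u$ shows that $\tilde u/2$ is
$\tau'$-admissible, and that
$$\sI_{\tau'}(\tilde u/2)\le\sI(u)+C\delta\int|u|\le2\sI(u).$$
Since $\tilde u\le-\beta/2$ on $\operatorname{supp}g$, (b) gives
$\sF_g(\tau')\ge c'\beta\int g-2\sI(u)$.

These $\tau'$ fill the $\delta^{2M+1}$-neighborhood of a two-dimensional cylinder. The uniform
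measure on it has $U\lesssim\log(1/\delta)$. By (c) and \eqref{EqUp},
$$c'\beta\int g-2\sI(u)\le C\lambda\log^2(1/r)\int g .$$
Take $\lambda$ to be a small multiple of $\beta/\log^2(1/r)$. Then $k\delta^M\lessapprox\sI(u)$.
\end{proof}

The next lemma is the central one. It bounds the size of the set on a submanifold where a
potential varies in every tangent direction transverse to $\{\sbb=0\}$. Fix $0<\kappa<1/4$, and
put $L=\delta^{-\kappa}$.

\begin{lemma}\label{LemCount}
There are $\theta_0=\theta_0(M,\kappa)>0$ and $C_0=C_0(M)$ with the following property. Let $u$ be
a potential, $V\subset\R^{2M}$ a subspace, and $\Phi$ a smooth self-map of $\R^{2M}$ with
$\|\Phi-\mathrm{id}\|_{C^2}\le L^{-7}$. Let $Z$ consist of those $p\in\Phi^{-1}(V)$ for which
$u(p)\le-1/L$ and
\begin{equation}\label{EqVary}
|h_\sbb|\le\theta_0|h|+L^2\delta\sup_{B(p,L^2\delta)}|\partial_hu|\qquad\text{for all }h\in V .
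\end{equation}
Then $Z$ is covered by $\lesssim L^{C_0}\delta^{-M}\sI(u)$ balls of radius $\delta$.
\end{lemma}
\begin{proof}
For $p\in Z$, consider the bounded set $\{\delta\nabla u(p+k):|k|\le L^2\delta\}$. Choose from it a
basis of its span with maximal volume. Allowing repetitions, call its members
$g_i=\delta\nabla u(p+k_i)$, $1\le i\le3M$. By Cramer's rule, \eqref{EqVary} gives
\begin{equation}\label{EqVary2}
|h_\sbb|\le\theta_0|h|+L^2\sum|g_i\cdot h|,\qquad h\in V .
\end{equation}
Let $k_\mu$, $1\le\mu\le\mu_0=\mu_0(M)$, list the following vectors: $0$, the $k_i$, and the $k_i$
shifted by $L^{-3}\delta$ in each coordinate direction. Divide $Z$ into $L^{O_M(1)}$ classes, in
each of which every $k_\mu/\delta$ and every $u(p+k_\mu)$ is constant up to $L^{-7}$. It suffices
to treat one class. Fix a point $p_0$ in it, and use the $k_\mu$ and $g_i$ of $p_0$ from now on.
Set
$$u_\mu=u(\cdot+k_\mu),\qquad \chi=\prod_\mu\zeta\big(L^6(u_\mu-u_\mu(p_0))\big),\qquad
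S=\sum_\mu du_\mu\wedge d'u_\mu .$$
Then $\chi=1$ on the $L^{-7}\delta$-neighborhood $Z'\subset\R^{3M}$ of the class. On
$\operatorname{supp}\chi$ we have $u\le-1/(2L)$ and, by taking difference quotients,
$|\delta\nabla u(\cdot+k_i)-g_i|\lesssim L^{-3}$.

Apply the Hahn--Banach theorem to each component of $h_\sbb$ in \eqref{EqVary2}. We obtain a linear
map $\Psi_0:\R^{3M}\to\R^M$, vanishing on $V$, and vectors $|c_i|\lesssim L^2$, such that
$$\Psi_0h=h_\sbb-\sum c_i\,(g_i\cdot h)+O_M(\theta_0|h|),\qquad h\in\R^{3M}.$$
Extend $\Phi$ by the identity in $\scc$, and put $\Psi=\Psi_0\circ\Phi$. Then $\Psi=0$ on $Z$,
$|\nabla\Psi|\lesssim L^2$, and $|\nabla^2\Psi|\lesssim L^{-5}$. On $\operatorname{supp}\chi$,
\begin{equation}\label{EqPsi}
|\partial_h\Psi-h_\sbb|\le C_M\theta_0|h|+CL^2\delta\sum_\mu|\partial_hu_\mu| .
\end{equation}

Let $G(w)=(\delta^2+|w|^2)^\kappa$ on $\C^M$, and write $\varphi=G(\Psi+i\scc)=\varrho^{2\kappa}$.
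On $\operatorname{supp}\chi$ we have $\delta\le\varrho\lesssim L^2$ and $\varphi\lesssim L$. The
complex Hessian of $G$ is at least $\kappa^2\varrho^{2\kappa-2}$, and
$|\nabla^iG|\le C_M\varrho^{2\kappa-i}$ for $i=1,2$. By \eqref{EqPsi},
$$\partial_h^2\varphi\ge\partial^2_{h_\sbb+ih_\scc}G
-\varrho^{2\kappa-2}\Big(C_M\theta_0|h|^2+CL^4\delta^2\sum_\mu|\partial_hu_\mu|^2\Big).$$
On functions of $\sbb+i\scc$, the operator $dd'$ is four times the complex Hessian. We now fix
$\theta_0\ll_M\kappa^2$. Since $\varrho^{2\kappa-2}\delta^2\le1$, we get
$dd'\varphi\ge\kappa^2\varrho^{2\kappa-2}\omega-L^5S$.

We also have $|\nabla\varphi|\lesssim L^2\varrho^{2\kappa-1}$ and
$|\partial_h\chi|^2\lesssim L^{12}\sum|\partial_hu_\mu|^2$. Because
$\pm dd'u_\mu\le\Omega_{u_\mu}+\omega$,
$$dd'(\chi^2)\ge-CL^{12}\Big(S+\omega+\sum\Omega_{u_\mu}\Big).$$
Applying Cauchy--Schwarz to the cross term $4\chi\,\partial_h\chi\,\partial_h\varphi$, we obtain
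$$dd'(\chi^2\varphi)\ge\tfrac12\kappa^2\chi^2\varrho^{2\kappa-2}\omega
-L^{18}\Big(S+\omega+\sum\Omega_{u_\mu}\Big).$$
The negative terms can be absorbed, since
$\omega+dd'e^{u_\mu}\ge e^{-1}(\Omega_{u_\mu}+du_\mu\wedge d'u_\mu)$. Indeed, the function
$$v=\frac1{2\mu_0}\sum_\mu(e^{u_\mu}-1)+L^{-19}\chi^2\varphi$$
satisfies $\Omega_v\ge\frac12\kappa^2L^{-19}\chi^2\varrho^{2\kappa-2}\omega$, so it is admissible.
Also $\frac1{2\mu_0}\sum u_\mu\le v\le0$, which gives $\sI(v)\le\sI(u)$. On $Z'$ we have
$|v|\gtrsim1/L$ and $\varrho\le2\delta$. Therefore
$$\sI(u)\gtrsim\int_{Z'}|v|\,\Omega_v^M\gtrsim L^{-1-21M}\delta^{-2M}|Z'| .$$
Each point of a $\delta$-separated subset of the class contributes
$\gtrsim(L^{-7}\delta)^{3M}$ to $|Z'|$. The lemma follows.
\end{proof}

\section{Proofs: A thickening lemma}\label{SecThick}
In this section $t$ is one-dimensional. A \emph{shaded set} is a finite set $X\subset\R^n$,
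together with sets of times $Y(x)$ such that $\min_x|Y(x)|\gtrapprox1$. Given maps
$\pi_t:\R^n\to\R^m$, linear maps $\Lambda_t$, and sets $S_x\subset\R^n$, write
$$U_t(S_x)=\bigcup_{x\in X,\ t\in Y(x)}\big(\pi_t(x)+\Lambda_tS_x\big).$$
All ellipsoids are centered at $0$. The next result says that heavily overlapping curves can be
thickened in a near-kernel direction at almost no cost in volume.

\begin{prop}\label{PropThick}
Fix $\ell\ge1$, $\epsilon_0>0$, and $L=\delta^{-\kappa}$ as above. There is $C_1=C_1(n,m,\ell)$
such that the following holds. Let $\pi_t(x)=\Lambda_tx+e_t(x)$ be smooth, and polynomial of
degree at most $\ell$ in $t\in[-1,1]$, with $\|\Lambda_t\|\lesssim1$ and
$\|e_t\|_{C^2(\R^n)}\le L^{-10}$. Let $X\subset B_1$ be a shaded set with at most $N_0$ points in
each $\delta$-ball, and let $S\subset B_1$ be an ellipsoid. Suppose
$$\#X\ge L^{C_1}N_0\delta^{-m}\sV,\qquad\text{where }\sV=\int|U_t(S)+B_\delta|\,dt .$$
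Then there are $X'\subset X$ with $\#X'\gtrapprox\#X$, and unit vectors $h(x)$ with
$|\Lambda_0h(x)|\le\epsilon_0$, such that the union over $X'$ satisfies
$$\int\big|U_t\big(S+[-L\delta,L\delta]h(x)\big)\big|\,dt\lessapprox\sV .$$
\end{prop}
\begin{proof}
Identify $\R^M$, $M=m(\ell+1)$, with the $\R^m$-valued polynomials in $z$ of degree at most $\ell$,
through their coefficients. Let $\bLa x$ and $\mathbf e(x)$ be the polynomials $\Lambda_zx$ and
$e_z(x)$. If $|\bLa h|\le1/L$ for some unit vector $h$, then $h(x)=h$ works. So assume
$|\bLa h|\ge|h|/L$ for all $h$.

Let $y\in\R^{M-m}$ range over the polynomials of degree less than $\ell$. For a small constant
$\theta\ll\epsilon_0\theta_0$, put
$$\bL(x,y)=(\bLa x-zy,\ \theta y),\qquad p(x,y)=\bL(x,y)+(\mathbf e(x),0).$$
Let $V$ be the range of $\bL$. The map $\bL$ has a left inverse of norm $O(L)$; let $\mathsf x$ be
its first component. Let $\Phi$ be the inverse of $q\mapsto q+(\mathbf e(\mathsf xq),0)$. Then
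$\|\Phi-\mathrm{id}\|_{C^2}\le L^{-7}$ and $\Phi(p(x,y))\in V$. The lines $p(x,y)$ recover the
curves:
\begin{equation}\label{EqLift}
\Pi_{t/\theta}\big(p(x,0)+\bL(\xi,y)\big)=\pi_z(x)+\Lambda_z\xi+(t-z)y .
\end{equation}
The value of this polynomial at $z=t$ is $\pi_t(x)+\Lambda_t\xi$. The map $y\mapsto(t-z)y$
parameterizes the kernel of evaluation at $t$, with bounded distortion.

Let $\nu$ be uniform on the points $p(x,0)$, $x\in X$. Push forward by $\bL$ a standard even bump
density adapted to $S\times B_1$, and convolve with a standard bump on $B^{3M}(\delta)$. Call the
result $\phi$. Apply Lemma \ref{LemMake}, with $A$ a large constant, where $F_{t/\theta}$ consists
of the polynomials of norm $O(1)$ whose value at $t$ lies in $U_t(S)+B_{C\delta}$. Its hypothesis
holds by \eqref{EqLift}.

We obtain a potential $u$ with $\sI(u)\lessapprox\sV$, a number $\beta\gtrapprox1$, and a set
$X_1\subset X$ with $\#X_1\gtrapprox\#X$ on which $u(p(x,0))\le-3\beta$. By the choice of $\phi$,
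for a small $c>0$,
\begin{equation}\label{EqDeep}
u\big(p(x,0)+\bL(\xi,y)\big)\le-2\beta\qquad(x\in X_1,\ \xi\in c\beta S,\ |y|\le c\beta).
\end{equation}
More generally, translation by such an $\bL(\xi,y)$ changes $u$ by at most $\beta/2$ everywhere.

Let $X_2$ consist of those $x\in X_1$ for which \eqref{EqVary} holds at $p(x,y)$ for all
$|y|\le c\beta$. If the $x$ are $CL\delta$-separated and the $y$ are $C\delta$-separated, then the
$p(x,y)$ are $2\delta$-separated. So Lemma \ref{LemCount} gives
$$L^{-n}N_0^{-1}\#X_2\,\delta^{m-M}\lessapprox L^{C_0}\delta^{-M}\sV .$$
With $C_1=C_0+n+1$, the set $X'=X_1\setminus X_2$ therefore has $\#X'\gtrapprox\#X$.

Fix $x\in X'$. There are $|y|\le c\beta$ and $\mathbf h=\bL(h,y')$ such that
$$\theta|y'|>\theta_0|\mathbf h|,\qquad
|\partial_{\mathbf h}u|\le L^{-2}\delta^{-1}|\mathbf h|\ \text{ on }B(p(x,y),L^2\delta).$$
The first inequality gives $|\bLa h-zy'|<(\theta/\theta_0)|y'|$. Hence $h\ne0$ and
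$|y'|\lesssim|h|$. Normalize $|h|=1$. Looking at constant coefficients, we find
$|\Lambda_0h|\le\epsilon_0$. Take $h(x)=h$.

Along $p(x,y)+[-L\delta,L\delta]\mathbf h$, the function $u$ changes by $O(1/L)\le\beta/2$. By
\eqref{EqDeep} and the sentence after it, $u\le-\beta$ on the sum of this segment with
$\bL(c\beta S\times B_{c\beta})$. Now apply Lemma \ref{LemProj} at time $t/\theta$. By
\eqref{EqLift} and Fubini's theorem,
$$\beta^{M-m}\big|U_t\big(c\beta S+[-L\delta,L\delta]h(x)\big)\big|\lessapprox\sV$$
for every $t$. Finally, $\Lambda_tS$ is covered by $O(\beta^{-m})$ translates of
$c\beta\Lambda_tS$.
\end{proof}

\section{Proofs: The covering estimate}\label{SecCover}
\subsection{Porous sets}
Consider families $\pi_t(x)$, with $t\in[0,a]$ and $x\in B^n(2a)$, which lie in a fixed bounded
subset of $C^\infty$. Assume that, for a fixed $k$ and all $t$, $x$, and $P$ with orthonormal
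columns,
\begin{equation}\label{EqFT}
\max_{i\le k}\big|\partial_t^i\det(\partial_x\pi_t(x)P)\big|\gtrsim1 .
\end{equation}
We write $F_t$ for the slices of a set $F\subset[0,a]\times\R^m$.

\begin{prop}\label{PropPorous}
For $\vartheta>0$ there is $C_2=C_2(n,m,k,\vartheta)$ such that the following holds for every
sufficiently small fixed $\sigma>0$, with $H=\delta^{-\sigma}$. Suppose each $F_t$ is a union of
dyadic $\delta$-cubes, and has density $\lesssim H^{-\vartheta}$ in every ball of radius $H\delta$.
Suppose $X\subset B^n(a)$ is $\delta$-separated, and $|\{t:\pi_t(x)\in F_t\}|\gtrapprox1$ uniformly
for $x\in X$. Then $\#X\le H^{C_2}\delta^{-m}|F|$.
\end{prop}
\begin{proof}
Suppose not, along a subsequence. Put
$$H_1=H^{k+4},\qquad H_*=H_1^{m+2},\qquad r_0=H_*^{-m-4},\qquad\tilde\delta=\delta/r_0 .$$
Keeping a fraction $\gtrsim r_0^n/H$ of $X$, we may assume that $X\subset B(x_0,r_0)$, and that the
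times with $\pi_t(x)\in F_t$ have density $\gtrapprox1$ in one common interval of length $1/H$.
Rescale that interval to $[0,1]$, and let $Y(x)$ be the set of these times. Replace $\pi$ by its
Taylor polynomial in $t$ of degree $\lceil2/\sigma\rceil$; the error is $O(\delta^2)$ in $C^1_x$.
Put $\Lambda_t=\partial_x\pi_t(x_0)$. By \eqref{EqFT},
\begin{equation}\label{EqDet}
\sup_{[0,1]}|\det\Lambda_tP|\gtrsim H^{-k}\quad\text{for all }P .
\end{equation}
Also $\int|U_t(B_\delta)|\,dt\lesssim H|F|$, and $U_t(B_\delta)$ has density
$\lesssim H^{-\vartheta}$ in every ball of radius $H\delta$.

A \emph{refinement} is a shaded set obtained by shrinking $X$ and the $Y(x)$. By Remez's
inequality, given a polynomial of bounded degree, we may shrink the $Y(x)$ so that on them its
absolute value is $\gtrapprox$ its supremum. Let $C_1$ be the constant of Proposition
\ref{PropThick} for $\ell=m\lceil2/\sigma\rceil$. Fix $\kappa$ so small that
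$L=\tilde\delta^{-\kappa}$ satisfies $L^{C_1+10}\le H$. For an ellipsoid $R$ define
$$\sD(R)=\sup_{t,y}|U_t(R)\cap B(y,H_*\delta)| .$$
Refinement does not increase this quantity.

\medskip\noindent\textbf{Claim.} \emph{Suppose $B_\delta\subset R\subset B_{H_*\delta}$, fewer than
$m$ semi-axes of $R$ are $\ge H_1\delta$, and $\#X\ge H_*^{n+m+1}\delta^{-m}|F|$. Then there are a
refinement keeping a fraction $L^{-n}$ of $X$, and an ellipsoid $R'$, such that}
$$R\subset R'\subset C(R+B_{LH_*\delta/H_1}),\qquad|R'|\ge L^{1/2}|R|,\qquad
\sD_{\rm new}(R')\lessapprox\sD_{\rm old}(R).$$

\emph{Pigeonholing.} Tile $\R^m$ by cubes $Q$ of side $H_*\delta$. Say $x$ occupies $(t,Q)$ if
$t\in Y(x)$ and $\pi_t(x)\in Q$. After a refinement keeping a fraction $\gtrapprox1$ of $X$, there
is $\mu$ such that each pair has at most $\mu$ occupants, and the occupied pairs have total measure
$\lessapprox\#X/\mu$. Thus
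\begin{equation}\label{EqPig}
\int|U_t(R)|\,dt\lessapprox\sD_{\rm old}(R)\,\#X/\mu .
\end{equation}

\emph{Rescaling.} For some $1\le i\le m$, no semi-axis of $R$ lies in
$[H_1^i\delta,H_1^{i+1}\delta)$. Put $\lambda=H_1^{i+1}\delta$, and let $P_0$ be the span of the
semi-axes of length at least $\lambda$. Use the axes of $R$ as coordinates. Let $G$ be the positive
diagonal matrix for which $GB_\delta$ is $R$ with these semi-axes shortened to $\lambda$. Then
$1\le G\le H_*$.

Among the $m\times m$ minors of $\Lambda_tG$, let $\Delta(t)$ have the largest supremum norm
$\Delta_*$. By \eqref{EqDet}, $\Delta_*\gtrsim H^{-k}$. Shrink the $Y(x)$ so that
$|\Delta|\gtrapprox\Delta_*$ on them. Let $A(t)$ be the adjugate of the corresponding submatrix,
divided by $\Delta_*$. Define
$$\tilde\pi_t(x)=r_0^{-1}A(t)\big(\pi_t(x_0+r_0Gx)-\pi_t(x_0)\big),\qquad
\tilde\Lambda_t=A(t)\Lambda_tG,\qquad S=r_0^{-1}G^{-1}R .$$
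By Cramer's rule, $\tilde\Lambda_t$ has entries bounded by $1$, and contains
$(\Delta(t)/\Delta_*)I$ as a submatrix. Since $\|A(t)\|\lesssim H_*^m$, the nonlinear part of
$\tilde\pi_t$ is $O(H_*^{-2})$ in $C^2(B_2)$. We cut it off outside $B_1$. For the remaining
times, this change of variables multiplies volumes in $\R^m$ by $r_0^{-m}\Delta_*^{-1}$, up to
factors $\lessapprox1$ in both directions. For those times, $\tilde\Lambda_tS$ also contains a ball
of radius $\gtrapprox\tilde\delta$. In the notation of Proposition \ref{PropThick} at scale
$\tilde\delta$, we therefore have $N_0\lesssim H_*^n$ and
$$\tilde\delta^{-m}\sV\lessapprox\delta^{-m}\Delta_*^{-1}\int|U_t(R)|\,dt
\lesssim H^{k+1}H_*^m\delta^{-m}|F| .$$
So the lower bound on $\#X$ required there holds.

\emph{The new direction.} Extend $P_0$ to an $m$-plane, with orthonormal basis $P$. Choose $t_0$
with $|\Delta(t_0)|\gtrsim\Delta_*$ and $|\det\Lambda_{t_0}P|\gtrsim H^{-k}$. We check that
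$|\tilde\Lambda_{t_0}v|\gtrsim1$ for unit vectors $v\in P_0$. Otherwise, as $\tilde\Lambda_{t_0}$
has a bounded right inverse, $v+w\in\ker\tilde\Lambda_{t_0}$ for some $|w|\le1/2$. Then
$G(v+w)\in\ker\Lambda_{t_0}$ makes an angle $O(1/H_1)$ with $P_0$. This is impossible, since
$|\Lambda_{t_0}v'|\gtrsim H^{-k}|v'|$ on $P_0$.

Apply Proposition \ref{PropThick} with the origin of time at $t_0$, and with $\epsilon_0$ a small
constant. The vectors $h(x)$ are then at distance $\gtrsim1$ from $P_0$. The semi-axes of $S$
orthogonal to $P_0$ equal $\tilde\delta$. Returning to the original coordinates, the sets
$R_x=R+[-L\delta,L\delta]Gh(x)$ therefore satisfy $|R_x|\gtrsim L|R|$. By \eqref{EqPig}, the union
over $X'$ satisfies
$$\int|U_t(R_x)|\,dt\lessapprox\sD_{\rm old}(R)\,\#X/\mu .$$

\emph{Conclusion of the claim.} Fix $C$ so that $\pi_t(x)+\Lambda_tR_x\subset CQ$ whenever $x$
occupies $(t,Q)$. Call $(t,Q)$ heavy if $|U_t(R_x)\cap CQ|\ge\Theta\sD_{\rm old}(R)$. The heavy
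pairs have measure $\lessapprox\#X/(\Theta\mu)$. For a suitable $\Theta\lessapprox1$, they account
for less than half of $\sum_{X'}|Y(x)|$. Delete these occupations, and discard the $x$ which retain
less than a quarter of $Y(x)$. Then keep a fraction $\gtrsim L^{1-n}$ of the points, on which
$h(x)$ is within $1/L$ of one unit vector $h$.

The convex body $R_h=R+[-L\delta,L\delta]Gh$ satisfies $\frac12R_h\subset R_x$ for all remaining
$x$. Take an ellipsoid with $R_h\subset R'\subset CR_h$. It is covered by $O(1)$ translates of
$\frac12R_h$, so $\sD_{\rm new}(R')\lesssim\Theta\sD_{\rm old}(R)$. This proves the claim.

\medskip
Start from $R=B_\delta$, and apply the claim until $R$ has $m$ semi-axes $\ge H_1\delta$. Call this
a \emph{round}. For any bounded number of steps $R$ stays inside $B_{H_*\delta}$, because
$L\le H$. By the growth of $|R|$, a round has at most $2n\log H_*/\log L=O(1)$ steps. It therefore
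keeps a fraction $H_*^{-2n^2}$ of $X$.

At the end of a round, use \eqref{EqDet} to shrink the $Y(x)$ so that
$\Lambda_tR\supset B_{H^2\delta}$ and $|\Lambda_tB_\delta|\ge H^{-k-1}\delta^m$ on them. Every cube
of side $H\delta$ which meets $U_t(B_\delta)$ now lies in $U_t(R)$. By porosity,
$$\sD_{\rm new}(B_\delta)\lesssim H^{-\vartheta}\sD_{\rm new}(R)
\lessapprox H^{-\vartheta}\sD_{\rm old}(B_\delta).$$
On the other hand, $H^{-k-1}\delta^m\le\sD(B_\delta)\lesssim(H_*\delta)^m$. So the number of rounds
that can be completed is bounded in terms of $n,m,k,\vartheta$. If $C_2$ is large in terms of the
same quantities, $X$ has enough points to complete more rounds than this, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ThmCover}}
First consider one-parameter families satisfying \eqref{EqFT}. Let $[\nu]_{m,\delta}\le1$, and let
each $F_t$ be a union of dyadic $\delta$-cubes. Suppose $|\{t:\pi_t(x)\in F_t\}|\gtrapprox1$
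uniformly for $x\in E$. We show that
\begin{equation}\label{EqOne}
\nu(E)\lessapprox|F| .
\end{equation}
Fix a small $\vartheta>0$, and then a small $\sigma\le\vartheta/C_2$. Take dyadic scales
$r_0=\delta$ and $r_{i+1}\approx r_i^{1-\sigma}$, stopping at the first $r_j\ge\delta^\vartheta$.
Then $j=O(1)$. Define $G_i$ by letting its slice at $t$ be the union of the dyadic $r_i$-cubes in
which $F_t$ has density at least $(\delta/r_i)^\vartheta$. Thus $G_0=F$ and
$|G_i|\le\delta^{-\vartheta}|F|$. The slices of $G_i\setminus G_{i+1}$ have density at most
$(r_i/r_{i+1})^\vartheta$ in each dyadic $r_{i+1}$-cube.

The curve of each $x\in E$ spends time $\gtrapprox1$ in $G_j$ or in some $G_i\setminus G_{i+1}$. If
some curve does so in $G_j$, then $|G_j|\gtrapprox\delta^{m\vartheta}$, and
$\nu(E)\le1\lessapprox\delta^{-(m+1)\vartheta}|F|$. Otherwise, split $E$ into sets $E_i$ according
to $i$. Apply Proposition \ref{PropPorous} at scale $r_i$ to a maximal $r_i$-separated subset of
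$E_i$. This gives $\nu(E_i)\lesssim r_i^{-C_2\sigma}|G_i|\le\delta^{-2\vartheta}|F|$. Since
$\vartheta$ is arbitrary, \eqref{EqOne} follows.

Now let $\pi$ be unobstructed, with $t\in\R^N$. By compactness there is $k_0$ such that every
$\det(\partial_x\pi_t(0)P)$ has a nonzero Taylor coefficient of order at most $k_0$. Put
$\omega(s)=(s^{w_1},\dots,s^{w_N})$, where $w_i=w+(k_0+1)^i$ and $w$ is a large integer. Along this
curve, the monomials of degree at most $k_0$ have distinct orders, smaller than the orders of all
other monomials. So, for small $a$ and some $k$, the families $s\mapsto\pi_{t'+\omega(s)}$ satisfy
\eqref{EqFT}, uniformly for $|t'|\le2a$.

If the theorem fails for some $\epsilon$, it fails along a sequence with $\eta\to0$ and
$\delta\to0$; for $\delta$ bounded below it is trivial. Normalize $[\nu]_{m,\delta}=1$, and let $E$
be the set in the theorem. Let $F^{t'}$ have slices $F_{t'+\omega(s)}$. By Fubini's theorem, for
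each $x\in E$ there is a set of $t'$ of measure $\gtrapprox1$ for which the curve of $x$ spends
time $\gtrapprox1$ in $F^{t'}$. Integrating \eqref{EqOne} in $t'$ gives
$\nu(E)\lessapprox\int|F^{t'}|\,dt'\lesssim|F|$. This is a contradiction. \qed

\section{Proofs: Radon transforms}\label{SecRadon}
Assume $\gamma$ has finite projections and $[\nu]_\alpha\le1$. Take $a$ much smaller than the
radii in Lemma \ref{LemLoj} and Theorem \ref{ThmCover}. All cubes below are dyadic. Let $T_+$ be
the operator \eqref{EqT} formed with $|\psi|$ and $|K|$. We combine Lemma \ref{LemUnob}, Theorem
\ref{ThmCover}, and $K\in L^q$. For each $\epsilon>0$ there is $\eta>0$ such that
\begin{equation}\label{EqLevel}
\nu'\{T_+1_F\ge\delta^\eta\}\lesssim\delta^{-\epsilon}[\nu']_{m,\delta}|F|
\end{equation}
for every measure $\nu'$ and every union $F$ of $\delta$-cubes.

\begin{lemma}\label{LemLp}
Let $\epsilon>0$ and $p_0(\epsilon)\le p<\infty$. If $\operatorname{supp}\hat f\subset B_{1/\delta}$,
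then
$$\|Tf\|_{L^p(\nu)}\lesssim\delta^{-(m-\alpha+2\epsilon)/p}\|f\|_p\quad(\alpha\le m),\qquad
\|Tf\|_{L^{p\alpha/m}(\nu)}\lesssim\delta^{-2\epsilon/p}\|f\|_p\quad(\alpha>m).$$
\end{lemma}
\begin{proof}
Let $F$ be a nonempty union of $\delta$-cubes, and $E=\{T_+1_F\ge\delta^\eta\}$. If $\alpha\le m$,
\eqref{EqLevel} gives $\nu(E)\lesssim\delta^{\alpha-m-\epsilon}|F|$. If $\alpha>m$, then
$[\nu|_E]_m\le\nu(E)^{1-m/\alpha}$, so \eqref{EqLevel} gives
$\nu(E)^{m/\alpha}\lesssim\delta^{-\epsilon}|F|$. Off $E$ we have $T_+1_F\le|F|^{1/p}$, provided
$p\ge n/\eta$. This proves both estimates for $T_+1_F$, with $\epsilon$ in place of $2\epsilon$.

Let $f^*$ equal $\sup_Q|f|$ on each $\delta$-cube $Q$. Then
$\|f^*\|_p+\delta^n\|f^*\|_\infty\lesssim\|f\|_p$. Split $f^*$ into $O(\log(2/\delta))$ dyadic
level sets and a remainder bounded by $\delta^n\|f^*\|_\infty$, and sum.
\end{proof}

We now obtain cancellation. By finiteness of the right projection, the surfaces through a point
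which share a conormal come from a few small clusters of parameters. The covering estimate shows
that such clusters usually carry little weight.

\begin{prop}\label{PropGain}
If $\alpha>m$, there is $\eta_0>0$ such that $\|Tf\|_{L^1(\nu)}\lesssim\delta^{\eta_0}\|f\|_\infty$
whenever $\hat f$ is supported in $\{1/8\le\delta|\xi|\le1\}$.
\end{prop}
\begin{proof}
Let $\|f\|_\infty=1$, so that $|\nabla f|\lesssim1/\delta$. Put $b=\min(1,\alpha-m)$, and take a
dyadic $\rho_*\approx\delta^{b/(4N)}$. For a cube $Q$ of side $\ell\le1$, set
$w_Q=\nu(Q)/\ell^m\lesssim\ell^b$. For each $x$, select a cube containing $x$ which maximizes
$w_Q$ among those with side in $[\delta,\rho_*]$. At the cost of a logarithm, it suffices to treat
the restriction $\nu'$ of $\nu$ to the set where the selected side has one value $\rho$. By
maximality,
\begin{equation}\label{EqStop}
[\nu'|_Q]_{m,\delta}\lesssim w_Q\qquad\text{for every $\rho$-cube }Q .
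\end{equation}
If $\rho\le\delta^{1/2}$, every $\rho_*$-cube charged by $\nu'$ has $w_Q\lesssim\delta^{b/2}$. Then
$\nu'(\R^n)\lesssim\rho_*^{-N}\delta^{b/2}\approx\delta^{b/4}$, and we are done.

So assume $\rho>\delta^{1/2}$. Put $\theta=\rho_*^{1/2}$, and take a dyadic
$r\approx\theta^{c/2}$, where $c\le1$ comes from Lemma \ref{LemLoj} for $W^{\rm R}$. Both $\theta$
and $r$ are comparable to fixed positive powers of $\delta$, and $r\ge\rho$.

For $\rho$-cubes $Q$ and $R$, write $Q\sim R$ if $\gamma_t(x)\in R$ for some $x\in Q\cap B^n(a)$
and $|t|<a$. Fix one such $t=t_{QR}$; any other is within $O(\rho)$ of it. Each $Q$ is related to
$O(\rho^{-N})$ cubes $R$.

\emph{Crowded pairs.} For an $r$-cube $B$, let $F_B$ be the union of those $R$ with
$$\sum_{Q\subset B,\ Q\sim R}w_Q\ge r^{b/2}.$$
Call a pair $Q\sim R$ \emph{crowded} if $R\subset F_B$, where $B\supset Q$. By Chebyshev's
inequality $|F_B|\lesssim r^{-b/2}\nu(B)$. Also $[\nu|_B]_m\lesssim r^b$. By \eqref{EqLevel},
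\begin{equation}\label{EqBad1}
\sum_B\nu\{x\in B:T_+1_{F_B}(x)\ge\delta^\eta\}\lesssim\delta^{-\epsilon}r^{b/2}.
\end{equation}

\emph{Averaging along tangent planes.} Let $y_R$ be the center of $R$, and put
$W_{QR}=W^{\rm R}(t_{QR},y_R)$. With $\varphi\in C_0^\infty(B^N(1))$ a probability density, define
$$f_{QR}(y)=\int f(y+\delta\theta^{-1}W_{QR}s)\varphi(s)\,ds .$$
If $x\in Q$ and $\gamma_t(x)\in R$, then
$\gamma_t(x)+\delta\theta^{-1}W_{QR}s=\gamma_{t+\delta s/\theta}(x)+O(\rho\delta/\theta)$. We use
$\rho/\theta\le\theta$ and the regularity of $K$. For $x\in Q$, this gives
\begin{equation}\label{EqReplace}
Tf(x)=\sum_{R\sim Q}T(1_Rf_{QR})(x)+O\big(\theta+(\delta/\theta)^\varsigma\big).
\end{equation}

\emph{Orthogonality.} Fix $R$, and let $\sum'$ run over those $Q\sim R$ for which the pair is not
crowded. We claim that
\begin{equation}\label{EqOrth}
{\sum_Q}'\,w_Q\int_R|f_{QR}|^2\lesssim r^{b/2}|R| .
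\end{equation}
Since $\delta/\theta\ll\rho$, we may replace $f$ by $\chi f$, where $\chi$ is a smooth cutoff
adapted to $R$ and equal to $1$ on $3R$. Since $\rho>\delta^{1/2}$, the part of $\chi f$ with
frequencies $|\xi|\le1/(16\delta)$ is $O(\delta^j)$ in $L^2$, for every $j$. Also
$\sum'w_Q\lesssim r^{-n}$. By Plancherel's theorem, it suffices to prove
$${\sum_Q}'\,w_Q\,|\hat\varphi(\delta\theta^{-1}\xi W_{QR})|^2\lesssim r^{b/2},\qquad
|\xi|\ge1/(16\delta).$$
The terms with $|\xi W_{QR}|\ge\theta^{1/2}|\xi|$ contribute $O(\theta^jr^{-n})$, for every $j$. For
the other terms, Lemma \ref{LemLoj} places $t_{QR}$ in $O(1)$ balls of radius $r$. Now $Q$ is
within $O(\rho)$ of $\gamma_{t_{QR}}^{-1}(y_R)$, so these $Q$ lie in $O(1)$ cubes $B$. Each $B$
contributes at most $r^{b/2}$, because the pairs are not crowded. This proves \eqref{EqOrth}.

\emph{Conclusion.} Let $F_Q$ be the union of the $\delta$-cubes $q\subset R$ such that $Q\sim R$ is
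not crowded and $\sup_q|f_{QR}|\ge\delta^\epsilon$. By the gradient bound,
$\int_q|f_{QR}|^2\gtrsim\delta^{(n+2)\epsilon}|q|$ for each such $q$. Summing \eqref{EqOrth} in $R$
gives $\sum_Qw_Q|F_Q|\lesssim\delta^{-(n+2)\epsilon}r^{b/2}$. By \eqref{EqLevel} and
\eqref{EqStop},
\begin{equation}\label{EqBad2}
\sum_Q\nu'\{x\in Q:T_+1_{F_Q}(x)\ge\delta^\eta\}\lesssim\delta^{-(n+3)\epsilon}r^{b/2}.
\end{equation}
Fix $\epsilon$ so small that $\delta^{-(n+3)\epsilon}\lesssim r^{-b/4}$. The sets in \eqref{EqBad1}
and \eqref{EqBad2} then have $\nu'$-measure $O(r^{b/4})$, and $|Tf|\lesssim1$ on them. Elsewhere,
\eqref{EqReplace} gives
$|Tf|\lesssim\delta^\eta+\delta^\epsilon+\theta+(\delta/\theta)^\varsigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Take a Littlewood--Paley decomposition $f=\sum P_\delta f$, where $\widehat{P_\delta f}$ is
supported in $B_{1/\delta}$, and in $\{\delta|\xi|\ge1/8\}$ for $\delta<1$. Part (ii) follows by
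summing the first estimate of Lemma \ref{LemLp}.

For (i), put $\vartheta=1-m/\alpha$ and $\epsilon=\vartheta\eta_0/4$. For large $p_1$, the operator
$TP_\delta$ maps $L^{p_1}\to L^{p_1\alpha/m}(\nu)$ with norm $\lesssim\delta^{-2\epsilon/p_1}$. By
Proposition \ref{PropGain}, it maps $L^\infty\to L^1(\nu)$ with norm $\lesssim\delta^{\eta_0}$.
Interpolate, giving weight $\vartheta/p$ to the second estimate, where $p=p_1+\vartheta$. We obtain
$$\|TP_\delta\|_{L^p\to L^p(\nu)}\lesssim\delta^{\vartheta\eta_0/(2p)} .$$
Summing in $\delta$ proves (i) with $c=\vartheta\eta_0/4$.
\end{proof}

\section{Optimality}\label{SecOpt}
\begin{prop}
Let $\partial_t\gamma(0,0)$ be injective, $a$ small, $\psi(0)\ne0$, and $\int K\ne0$. Let
$0<\alpha\le m$ and $1<p<\infty$. If $T:L^p_s\to L^p(\nu)$ for every $\nu$ with
$[\nu]_\alpha\le1$, then $s\ge(m-\alpha)/p$.
\end{prop}
\begin{proof}
The surfaces $\Sigma_x$, with $x$ in a transversal $m$-plane, foliate a neighborhood of $0$. Let
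$\Phi$ be a smooth function without critical points which is constant on the leaves. Let $\nu$ be
Lebesgue measure on a small disc in the plane, and put $f=\chi e^{i\lambda\Phi}$, where the cutoff
$\chi$ equals $1$ on the surfaces through the disc. Then $|Tf|\approx1$ on the disc, while
$\|f\|_{L^p_s}\to0$ as $\lambda\to\infty$ if $s<0$. Hence $s\ge0$.

Next let $\nu$ be an Ahlfors regular measure of dimension $\alpha$ near $0$. The
$\delta$-neighborhood of $\bigcup_{x\in\operatorname{supp}\nu}\Sigma_x$ has measure
$O(\delta^{m-\alpha})$. So there is an $f$, smooth at scale $\delta$ and equal to $1$ on this
union, with $\|f\|_{L^p_s}\lesssim\delta^{(m-\alpha)/p-s}$. Since $|Tf|\approx1$ on
$\operatorname{supp}\nu$, letting $\delta\to0$ completes the proof.
\end{proof}

Thus Theorem \ref{ThmMain}(i) fails at $\alpha=m$ for every $\gamma$, and (ii) is sharp apart from
$\epsilon$. The second example also shows that the threshold $m$ in Corollary \ref{CorAC} cannot be
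lowered.

Finally, finiteness cannot be replaced by the curvature condition of \cite{CNSW}. The surface
$S=\{(t_1,t_1^2,t_2,t_2^2)\}\subset\R^4$ satisfies that condition, and has $m=2$. Let $C\subset\R$
be a self-similar Cantor set with $0<\dim_HC<1$, and put $E=C\times\{0\}\times\R^2$. Then
$\dim_HE>2$, but $E+S$ has measure zero.

\end{document}
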